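\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{parag}[theorem]{}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}

\title{Equivariant desingularization of spherical varieties and varieties of complexity one in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field of any characteristic. We prove that a $G$-variety has an equivariant resolution of singularities whenever a Borel subgroup has an orbit of codimension at most one. The resolution can be chosen to be a log-resolution of a given $G$-stable ideal.

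In particular, every spherical homogeneous space has a smooth equivariant completion with a simple normal crossing boundary, whether or not its stabilizer is reduced. The proof adapts the combinatorial strategy of Blanco for binomial ideals.
\end{abstract}

\section*{Introduction}

In characteristic zero, the constructive proofs of resolution of singularities \cite{Vi,BM97} are compatible with group actions. In positive characteristic, equivariant resolution is known for surfaces, by the canonical procedure of Lipman \cite{Li}. Threefolds can be resolved \cite{CP}, and resolution in higher dimension has recently been announced. The report \cite{JS} sketches a proof for characteristic large with respect to the dimension, and refers to a formal proof without that restriction. We do not use these announcements and we know of no equivariant form of them. A resolution that depends on choices need not respect a group action.

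For a reductive group, the basic invariant of an action is its \emph{complexity}, the least codimension of an orbit of a Borel subgroup. Normal varieties of complexity zero are called \emph{spherical}. They include toric varieties, flag varieties, symmetric varieties and reductive monoids. Luna and Vust \cite{LV} classified them by coloured fans. In characteristic zero, a spherical variety without colours is locally the product of an affine space and a toric variety \cite{BLV}, so it is resolved by making its fan regular.

Knop showed that the classification holds in positive characteristic \cite{Kn91}, but he obtained the product decomposition only up to a finite morphism \cite{Kn93}. This loss is real: a spherical variety without colours and with a regular fan can be singular (Example \ref{example}). Equivariant resolutions have been constructed for particular families. These include embeddings of reductive groups \cite{St}, \cite[Chapter 6]{BK}, symmetric varieties in characteristic different from two \cite{DS}, and certain spaces induced from groups \cite{Ta}. A given variety in characteristic zero can also be reduced modulo large primes \cite{BI}. For torus actions see \cite{KKMS} and the recent paper \cite{MN}. To our knowledge the general question was open, already for spherical varieties.

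Blanco \cite{Bl1,Bl2} treats binomial ideals in any characteristic, $p$-th powers included, by the following strategy. The usual order is replaced by the $E$-order, which sees only exponents along the strata of a divisor $E$. Combinatorial blow-ups then lead to a \emph{locally monomial} situation, and an algorithm for monomial ideals finishes the process. In the version of \cite{BE}, the purpose of the combinatorial blow-ups is to order finitely many monomials by divisibility. Other treatments of binomial varieties are \cite{BM06,AS}.

In this paper we use that strategy to prove equivariant resolution for all varieties of complexity zero or one, in every dimension and characteristic (Theorem \ref{main}). Knop's finite morphism may be inseparable or wildly ramified, and we make no attempt to describe it. We regard the function field of the variety as a linear subspace of the function field of the cover, and look only at the exponents of its Pl\"ucker coordinates along a stratum. Once finitely many of these exponents are ordered, the subspace has a basis of monomials times units, and the variety is locally monomial. We take the strategy from \cite{Bl2}, but use none of its theorems.

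Section \ref{basic} contains definitions and the local structure theory, which is essentially known. Section \ref{locmon} proves the local result. Section \ref{global} gives the algorithm and the main theorem.

\section{Basic definitions}\label{basic}

\begin{notation}
The field $k$ is algebraically closed, and varieties are irreducible. Let $G$ be a connected reductive group and $B=TU$ a Borel subgroup, with maximal torus $T$ and unipotent radical $U$. The complexity of a $G$-variety $X$ with function field $K$ is $c=\operatorname{tr.deg}_kK^B$.

If a connected group $H$ acts, $K^{(H)}$ denotes the multiplicative group of rational eigenfunctions. An \emph{$H$-stable point} is the generic point of an irreducible closed $H$-stable subset. All the blow-ups in this paper are followed by normalization.
\end{notation}

\begin{remark}\label{sumihiro}
We use three theorems of Sumihiro \cite{Su}. Every $G$-variety is the image of a quasi-projective $G$-variety under a projective birational equivariant morphism. A normal quasi-projective $G$-variety embeds equivariantly in the projective space of a $G$-module. A normal $T$-variety is covered by $T$-stable affine open sets.
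\end{remark}

\begin{definition}
Let $E$ be a reduced divisor on a normal variety $X$. The pair $(X,E)$ is \emph{toroidal} at a point if some open neighbourhood of the point has an \'etale morphism to a normal toric variety, under which $E$ is the inverse image of the toric boundary.
\end{definition}

This is an open condition. It differs from the use of the word ``toroidal'' for spherical varieties without colours.

\begin{remark}\label{toroidal}
Suppose that $(X,E)$ is toroidal everywhere.
\begin{enumerate}
\item If $D$ is a Weil divisor supported on $E$, then $\OO_X(-D)$ is locally generated by monomials. Hence the blow-up of a finite sum of such sheaves is again toroidal, with the inverse image of $E$ as boundary.
\item By \cite[Chapter II, \S2, Theorem 11*]{KKMS} there is a monomial ideal whose blow-up is smooth, and on it the inverse image of $E$ is a simple normal crossing divisor. Near a stratum, this ideal is generated by the monomials whose multiplicities along the components of $E$ lie in a set depending only on the stratum. A connected group that preserves $E$ preserves its components and strata. So it preserves this ideal.
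\end{enumerate}
\end{remark}

The next criterion is a form of Kato's logarithmic regularity \cite{Ka}.

\begin{lemma}\label{criterion}
Let $\xi$ be a point of a normal variety $X$. Let $Q$ be a finitely generated saturated submonoid of a lattice, without non-zero units and of rank $\dim\OO_{X,\xi}$. Suppose that a homomorphism $Q\to(\OO_{X,\xi},\cdot)$ maps $Q\setminus\{0\}$ to generators of the maximal ideal. Then $(X,E)$ is toroidal at $\xi$, where $E$ is the zero set of an interior element of $Q$.
\end{lemma}

\begin{proof}
Lift a separating transcendence basis of $k(\xi)/k$ to units $t_1,\ldots,t_e$. Near $\xi$ we get a morphism to $\Spec k[Q]\times\mathbb G_m^e$. It sends $\xi$ to the generic point of the closed orbit, and it is unramified at $\xi$. The target is normal and the two local rings have the same dimension. So the morphism is \'etale at $\xi$.
\end{proof}

\subsection{Charts and their finite covers}

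In this subsection $X$ is a normal projective $G$-variety with an ample $G$-linearized line bundle $\mathcal L$.

\begin{definition}
A \emph{model} of $X$ is obtained by a sequence of blow-ups of non-zero $G$-stable ideals. Let $H\subset G$ be a connected closed subgroup. An \emph{$H$-chart} is an $H$-stable open subset that meets every $G$-orbit.
\end{defin ition}

Intersections of charts are charts, and so are inverse images of charts in a model. The following lemma is a version of the usual procedure for removing colours \cite{LV,Kn91}.

\begin{lemma}\label{span}
Let $I\neq0$ be an $H$-stable ideal on an $H$-chart $X^\circ$. There are a model $X'\to X$, an $H$-chart $X'^\circ$ lying over $X^\circ$, and an invertible $G$-stable ideal $\mathfrak b$ on $X'$, such that $I\OO_{X'}=\mathfrak b$ on $X'^\circ$. The morphism $X'\to X$ is a local isomorphism outside $V(\mathfrak b)$.
\end{lemma}

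\begin{proof}
Extend $I$ to $X$ by taking the schematic closure of $V(I)$. Blow up $\sum_{g\in G}gI$, and let $\mathfrak b$ be the inverse image of this ideal. Then $I\OO_{X'}=\mathfrak bI'$ for an $H$-stable ideal $I'$ with $\sum_ggI'=\OO_{X'}$. Thus $V(I')$ contains no $G$-orbit. Remove $V(I')$ from the inverse image of $X^\circ$.
\end{proof}

The next statement is Knop's local structure theorem \cite{Kn93}. We include a proof of the form that we need.

\begin{proposition}\label{knop}
There is a parabolic subgroup $P\supset B$, with unipotent radical $P_u$, such that $H=P_uT$ has the following properties.
\begin{enumerate}
\item $K^H=K^B$.
\item For some $H$-chart $X^\circ$ of some model, there are a normal $T$-variety $M$ and a finite surjective $H$-equivariant morphism $P_u\times M\to X^\circ$.
\end{enumerate}
Here $P_u\times M$ is the $H$-variety $H\times^TM$.
\end{proposition}

\begin{proof}
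Consider the $B$-eigensections of the positive powers of $\mathcal L$. The line through one of them is stabilized by the parabolic subgroup whose simple roots are orthogonal to its weight. Taking products, we find an eigensection $\sigma$ whose stabilizer $P$ is contained in all the others. Let $L\supset T$ be the Levi subgroup of $P$.

(1) The set $X_\sigma=\{\sigma\neq0\}$ is affine and $P_u$ is unipotent. So $K^{P_u}$ is the fraction field of $k[X_\sigma]^{P_u}$. Every $B$-eigenvector in this ring is a quotient of eigensections, hence a $P$-eigenvector.

Suppose that $[L,L]$ acts non-trivially on a finite-dimensional $L$-submodule of the ring. Take a weight of the submodule that is maximal on the sum of the positive coroots of $L$. This maximum is positive, so a vector of that weight is a $B$-eigenvector but not a $P$-eigenvector. This is a contradiction. Hence $K^{P_u}=K^U$, and $K^H=K^B$.

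(2) Let $W$ be the span of $G\sigma$. Blowing up its base ideal gives a model with an equivariant morphism to the space of lines in $W^*$. Let $\mathbb A$ be the affine space $\{\sigma\neq0\}$ in the target, and let $X^\circ$ be its inverse image. It is a chart, since the translates of $\sigma$ have no common zero.

The module $W$ is the sum of $k\sigma$ and of lower weight spaces. The linear form that kills the latter is a $T$-fixed point $o\in\mathbb A$, whose reduced stabilizer is the parabolic subgroup opposite to $P$. The orbit $P_uo$ is closed in $\mathbb A$, because $P_u$ is unipotent. It is the quotient of $P_u$ by an infinitesimal subgroup scheme.

Let $u_1,\ldots,u_m$ be root coordinates on $P_u$. For a suitable power $q$ of the characteristic exponent, the $u_j^q$ are functions on $P_uo$. Extend them to $T$-eigenfunctions on $\mathbb A$, and let $Z\subset\mathbb A$ be the zero set of these $m$ functions.

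The fibre of $P_u\times Z\to\mathbb A$ over $o$ is the single point $(1,o)$. A regular cocharacter in the appropriate Weyl chamber grades both coordinate rings positively, and the morphism is homogeneous. So it is finite. It is surjective because $\dim Z\geq\dim\mathbb A-m$.

By base change, $P_u\times Z'\to X^\circ$ is finite and surjective, where $Z'$ is the inverse image of $Z$. Let $M$ be the normalization of a component of $Z'$ for which this morphism is still surjective.
\end{proof}

\begin{parag}\label{setup}
Fix $H$, $X^\circ$ and $Y=P_u\times M$ as above. From now on, \emph{stable} means $H$-stable, \emph{chart} means $H$-chart, and \emph{monomial} means element of $k(Y)^{(H)}=k(M)^{(T)}$.

Let $X'\to X^\circ$ be an $H$-equivariant birational morphism with $X'$ normal, and let $Y'$ be the normalization of $X'$ in $k(Y)$. Then $Y'$ maps equivariantly to $P_u$, so it again has the form $P_u\times M'$. Thus the cover persists when we shrink the chart or pass to a model. Every stable point of $X'$ is the image of a stable point of $Y'$.

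We say that $f\in K^{(H)}$ is \emph{resolved} at a point if $f$ or $f^{-1}$ is regular there. If $\mathfrak d$ is the ideal of denominators of $f$, then $\mathfrak d+f\mathfrak d$ is stable. Applying Lemma \ref{span} to this ideal resolves $f$ on the whole of the new chart.

If $c=1$, choose a non-constant $\varphi\in K^H$ and resolve it, so that $\varphi:X^\circ\to\mathbb P^1$ is a morphism. A stable point of $X^\circ$ or $Y$ is \emph{horizontal} if it maps to the generic point of $\mathbb P^1$. If $c=0$, all stable points are called horizontal. We assume $c\leq1$ from here on.
\end{parag}

\begin{notation}
For a stable point $y\in Y$, let $\Gamma(y)$ be the group of monomials modulo those that are units at $y$. We call the class of a monomial its \emph{exponent}. Let $Q(y)\subset\Gamma(y)$ consist of the exponents of the monomials that are regular at $y$.
\end{notation}

The following lemma contains the usual description of torus actions of complexity at most one; compare \cite{KKMS,Ti}.

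\begin{lemma}\label{structure}
Let $y\in Y$ be a stable point.
\begin{enumerate}
\item The ring $\OO_{Y,y}$ is a localization of the ring generated by $k[P_u]$ and the monomials regular at $y$. The ideal of any stable subvariety through $y$ is generated by monomials.
\item $\Gamma(y)$ is a lattice of rank $\dim\OO_{Y,y}$. The monoid $Q(y)$ is finitely generated and saturated, and it generates $\Gamma(y)$.
\item The image of $K^{(H)}$ in $\Gamma(y)$ has finite index.
\item There are finitely many horizontal stable points, and finitely many stable points in each fibre of $\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Stable subvarieties of $Y$ come from $T$-stable subvarieties of $M$, so we regard $y$ as a point of $M$. Choose a $T$-stable affine neighbourhood, whose ring is generated by monomials $g_1,\ldots,g_s$. Its $T$-stable ideals are spanned by monomials. This gives (1).

Put $V=\OO_{M,y}\cap k(M)^T$. If $y$ is horizontal, then $V=k(M)^T$. Otherwise $V$ is the local ring of a point over $\varphi(y)$ on the smooth curve with function field $k(M)^T$. In both cases $V$ is a valuation ring of $k(M)^T$. So a linear combination of products of the $g_j$, all of the same weight, is a $V$-multiple of one of these products.

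It follows that the prime ideal of $y$ is determined by $V$ and by the set of those $g_j$ that vanish at $y$. This gives (4).

The ideal of denominators of a monomial is $T$-stable. Hence $Q(y)$ generates $\Gamma(y)$, and $Q(y)$ is generated by the $g_j$ together with a uniformizer of $V$, if there is one. By normality $Q(y)$ is saturated and $\Gamma(y)$ is torsion free.

Let $\Lambda$ be the group of weights of all monomials, and $\Lambda'$ the group of weights of those that are units at $y$. Then
$$\rk\Gamma(y)=\rk\Lambda-\rk\Lambda'+\dim V.$$
We have $\dim M=\rk\Lambda+c$. The closure of $y$ has weight lattice $\Lambda'$, and its field of invariants is the residue field of $V$. So it has dimension $\rk\Lambda'+c-\dim V$. This proves (2).

Finally, let $g$ be a monomial and $d=[k(Y):K]$. The norm of $g$ lies in $K^{(H)}$, and its quotient by $g^d$ is $T$-invariant. If $V$ is not a field, a local parameter of $\mathbb P^1$ at $\varphi(y)$ gives an element of $K^H$ of positive order in $V$. This proves (3).
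\end{proof}

\section{Locally monomial resolution}\label{locmon}

\begin{definition}
For a stable point $\xi$, let $E_\xi$ be the union of the stable prime divisors through $\xi$. The variety is \emph{locally monomial} at $\xi$ if it is toroidal at $\xi$ with boundary $E_\xi$.
\end{definition}

By Lemmas \ref{criterion} and \ref{structure}, the cover $Y$ is locally monomial at all its stable points. This can fail for $X^\circ$.

\begin{example}\label{example}
Let $\operatorname{char}k=2$, and let $G=SL_2\times SL_2$ act on the tangent bundle of $\mathbb P^1\times\mathbb P^1$. Use coordinates $u_1,u_2$ on the base and $t_1,t_2$ on the fibres. The derivation
$$\partial=t_1\partial_{u_1}+t_2\partial_{u_2}$$
is globally defined and $G$-invariant, because the derivative of a M\"obius transformation is a square. Let $X$ be the quotient by $\partial$. With $s_i=u_i^2$ and $z=t_2u_1+t_1u_2$, it has the chart
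$$z^2=t_2^2s_1+t_1^2s_2.$$
Indeed, this hypersurface is normal and its function field is the field of constants of $\partial$.

The variety $X$ is spherical and has no colours. The regular eigenfunctions on the chart are the monomials in $t_1,t_2$, so its fan is regular. Nevertheless $X$ is singular along $t_1=t_2=z=0$.

The function $z$ is not a monomial times a unit. After blowing up $(t_1,t_2)$ we have, say, $t_2=rt_1$ and $z=t_1z'$. The new equation $z'^2=r^2s_1+s_2$ is smooth.
\end{example}

The next proposition says that the remedy of this example always works. Resolving a quotient $x^a/x^b$ means that the binomial $x^a-x^b$ becomes a monomial times $1-g$, with $g$ a regular monomial. This is the shape produced by the combinatorial stage of \cite{Bl2,BE}.

\begin{proposition}\label{key}
For every stable point $y\in Y$ there is a finite set $\mathcal F(y)\subset K^{(H)}$ with the following property.

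Let $X'\to X^\circ$ be an $H$-equivariant birational morphism with $X'$ normal. Let $y'\in Y'$ be a stable point over $y$, and let $\xi'$ be its image in $X'$. If all the elements of $\mathcal F(y)$ are resolved at $\xi'$, then $X'$ is locally monomial at $\xi'$.
\end{proposition}

\begin{remark}
The proposition is a relative of local uniformization for Abhyankar valuations \cite{KK,Te}, with a whole cone of valuations in place of a single one. The use of a dominant minor in Step 4 below is the classical way to find an orthogonal basis of a subspace over a valued field; compare \cite{BGR}.
\end{remark}

\begin{proof}[Proof of Proposition \ref{key}]
We shall use the following consequence of going down. Let $R$ be a normal noetherian local domain, and let $\tilde R$ be the localization at a maximal ideal of a finite extension domain of $R$. Then every height one prime of $R$ lies under a prime of $\tilde R$, and therefore
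\begin{equation}\label{intersection}
\operatorname{Frac}(R)\cap\tilde R=R.
\end{equation}

\medskip\noindent\emph{Step 1. A monomial basis.}
Let $\xi\in X^\circ$ be the image of $y$. The completions
$$A=\widehat{\OO}_{X,\xi}\subset\tilde A=\widehat{\OO}_{Y,y}$$
form a finite extension of normal domains. Call their fraction fields $F\subset\tilde F$.

Write $\Gamma=\Gamma(y)$ and $Q=Q(y)$. Let $\Gamma_0\subset\Gamma$ be the image of $K^{(H)}$, let $N$ be its index, and put $Q_0=Q\cap\Gamma_0$.

Choose a coefficient field $\tilde\kappa$ of $\tilde A$ and a multiplicative system of monomials representing $\Gamma$. By Lemma \ref{structure}(1) the map $\tilde\kappa[[Q]]\to\tilde A$ is surjective. It is an isomorphism, since its source is a domain of the same dimension.

We now choose different representatives $x^a$, for $a\in\Gamma$, adapted to $K$. For $b\in\Gamma_0$, take $x^b\in K^{(H)}$ in such a way that $b\mapsto x^b$ is a homomorphism. Extend this coset by coset, so that
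$$x^{a+b}=x^ax^b\qquad(a\in\Gamma,\ b\in\Gamma_0).$$
By (\ref{intersection}), $x^b$ belongs to $A$ when $b\in Q_0$.

Let $\kappa$ be a coefficient field of $A$. It need not be contained in $\tilde\kappa$. Choose units $e_1=1,e_2,\ldots,e_r$ of $\tilde A$ whose residues form a $\kappa$-basis of the residue field.

For a subset $\Sigma\subset\Gamma$ with $\Sigma+Q\subset\Sigma$, put
$$[\Sigma]=\sum_{a\in\Sigma}x^a\tilde A\ \subset\ \tilde F.$$
Suppose first that $\Sigma$ is a finite union of translates of $Q$. Filter $[\Sigma]$ by an integral linear form that is positive on $Q\setminus\{0\}$. Since $\tilde A\cong\tilde\kappa[[Q]]$, the elements $e_lx^a$ with $a\in\Sigma$ give a $\kappa$-basis of the associated graded space. Hence $[\Sigma]$ is the set of series in these elements with coefficients in $\kappa$, and the expansion is unique.

In particular $A_0=\kappa[[x^b:b\in Q_0]]$ is a subring of $A$. Let $F_0$ be its fraction field.

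Let $\varepsilon_1=1,\varepsilon_2,\ldots,\varepsilon_n$ be the products $e_lx^a$, where $a$ runs over representatives of $\Gamma/\Gamma_0$. Thus $\varepsilon_i$ is a unit times $x^{a_i}$ for some $a_i\in\Gamma$. Group the terms of a series according to the $\varepsilon_i$. Since $Q$ is a finite union of translates of $Q_0$, we get
\begin{equation}\label{sum}
[\Sigma]=\bigoplus_{i=1}^n\Bigl(\ \sum_{b\in\Gamma_0,\ b+a_i\in\Sigma}A_0x^b\Bigr)\varepsilon_i.
\end{equation}
Taking unions, this holds for every $\Sigma$ with $\Sigma+Q\subset\Sigma$. It follows that $\varepsilon_1,\ldots,\varepsilon_n$ is a basis of $\tilde F$ over $F_0$.

\medskip\noindent\emph{Step 2. The set $\mathcal F(y)$.}
The field $F$ is an $F_0$-subspace of $\tilde F$, of dimension $m$ say. Write a basis of $F$ in terms of the $\varepsilon_i$. Let $p_I$ be the maximal minors of the resulting matrix, where $I\subset\{1,\ldots,n\}$ and $|I|=m$. After rescaling the basis, all the $p_I$ lie in $A_0$.

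Put $a_I=\sum_{i\in I}a_i$ and
$$\Delta=\{\,b+a_I\ :\ x^b\text{ occurs in the series }p_I\,\}.$$
This set lies in a finite union of translates of $Q$. So it has a finite subset $\Delta_0$ with $\Delta\subset\Delta_0+Q$. Define
$$\mathcal F(y)=\{\,x^{N(d-d')}\ :\ d,d'\in\Delta_0\,\}\ \subset\ K^{(H)}.$$

\medskip\noindent\emph{Step 3. The local rings of $X'$ and $Y'$.}
Let $X'$, $y'$ and $\xi'$ be as in the statement. Let $Q'\subset\Gamma$ be the inverse image of $Q(y')$ under the surjection $\Gamma\to\Gamma(y')$. It is a finitely generated saturated monoid. Let $Q^+$ be its set of non-units. Since $y'$ maps to $y$, we have $Q\setminus\{0\}\subset Q^+$.

Let $(R,\mm)$ be the local ring of $X'\times_{X^\circ}\Spec A$ at the unique point over $\xi'$. Let $(\tilde R,\tilde\mm)$ be the local ring of $Y'\times_Y\Spec\tilde A$ at the unique point over $y'$.

By excellence, the map $\OO_{X',\xi'}\to R$ is faithfully flat with regular fibres. The maximal ideal of $\OO_{X',\xi'}$ generates $\mm$. The same statements hold for $\OO_{Y',y'}\to\tilde R$. The ring $R$ is normal with fraction field $F$, and (\ref{intersection}) gives $R=F\cap\tilde R$.

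The quotient $[Q']/[Q^+]$ is the group algebra over $\tilde\kappa$ of the units of $Q'$. So $\mathfrak q=[Q^+]$ is a prime ideal of $[Q']$. By Lemma \ref{structure}(1) applied to $y'$, we have $\tilde R=[Q']_{\mathfrak q}$.

The ring $[Q']$ is finite over $A_0[x^b:b\in Q'\cap\Gamma_0]$. By (\ref{sum}), the contraction $\mathfrak q_0$ of $\mathfrak q$ is generated by the $x^b$ with $b\in Q^+\cap\Gamma_0$. Let $R_0\subset R$ be the localization at $\mathfrak q_0$.

Any prime over $\mathfrak q_0$ contains $\mathfrak q$, so $\mathfrak q$ is the only such prime. We can therefore localize (\ref{sum}) at $\mathfrak q_0$, and we obtain, for every $a\in\Gamma$,
\begin{equation}\label{localsum}
x^a\tilde\mm=\bigoplus_{i=1}^n\Bigl(\ \sum_{b\in\Gamma_0,\ b+a_i\in a+Q^+}R_0x^b\Bigr)\varepsilon_i.
\end{equation}

\medskip\noindent\emph{Step 4. A basis of $F$ made of monomials times units.}
The elements of $\mathcal F(y)$ are resolved at $\xi'$, and $Q'$ is saturated. So for any $d,d'\in\Delta_0$, either $d-d'$ or $d'-d$ lies in $Q'$. Hence there is $d_0\in\Delta_0$ with $\Delta\subset d_0+Q'$. Write $d_0=b_0+a_J$, where $x^{b_0}$ occurs in $p_J$.

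A series in $A_0$ is a finite $A_0$-linear combination of monomials that occur in it. Therefore
$$p_I\in x^{d_0-a_I}\tilde R\qquad\text{for all }I.$$
For the same reason $p_J/x^{b_0}$ lies in $A_0[x^b:b\in Q'\cap\Gamma_0]$. Its constant term is not zero, so it is not in $\mathfrak q_0$. Thus $p_J$ is $x^{b_0}$ times a unit of $R_0$.

By Cramer's rule, $F$ has the $F_0$-basis
$$z_i=\varepsilon_i+\sum_{j\notin J}\pm\frac{p_{(J\setminus\{i\})\cup\{j\}}}{p_J}\,\varepsilon_j,\qquad i\in J.$$
The coefficient of $\varepsilon_j$ lies in $x^{a_i-a_j}\tilde R$. Hence $z_i\in x^{a_i}\tilde R$.

By (\ref{localsum}), the $i$-th coordinate of an element of $x^{a_i}\tilde\mm$ lies in the maximal ideal of $R_0$. The $i$-th coordinate of $z_i$ is $1$. Consequently $z_i$ is $x^{a_i}$ times a unit of $\tilde R$.

Now let $h\in\mm$. Then $h=\sum_{i\in J}h_iz_i$, where $h_i$ is the $i$-th coordinate of $h$. Apply (\ref{localsum}) with $a=0$. It shows that $h$ is an $R_0$-linear combination of the elements
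$$x^bz_i,\qquad i\in J,\quad b\in\Gamma_0,\quad b+a_i\in Q^+.$$
These elements lie in $F\cap\tilde\mm=\mm$. So they generate $\mm$, and each of them is a monomial times a unit of $\tilde R$.

\medskip\noindent\emph{Step 5. Descent to $X'$.}
Write $\OO=\OO_{X',\xi'}$. Let $g$ be one of the generators just found, and let $a$ be the exponent of the corresponding monomial. Then $x^{Na}\in\OO$, and $g^N/x^{Na}$ is a unit of $R$.

Every prime divisor of $\Spec\OO$ pulls back to a non-empty reduced divisor of $\Spec R$. Hence $\dv(x^{Na})=ND$ for an integral Weil divisor $D$ on $\Spec\OO$, and $\OO(-D)\otimes R=gR$. By faithful flatness $\OO(-D)$ is principal. A generator differs from $g$ by a unit of $R$, so it is $x^a$ times a unit of $\OO_{Y',y'}$. Again by faithful flatness, the elements obtained in this way generate the maximal ideal of $\OO$.

Let $\Gamma_1\subset\Gamma(y')$ be the group of exponents of those monomials that lie in $K$ up to a unit of $\OO_{Y',y'}$. It has finite index, so its rank is $\dim\OO$. Choose a homomorphism $\Gamma_1\to K^*$ representing these exponents.

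By (\ref{intersection}), the monoid $Q_1=\Gamma_1\cap Q(y')$ maps to $\OO$. We have just shown that $Q_1\setminus\{0\}$ generates the maximal ideal. By Lemma \ref{structure}(1), an interior element of $Q_1$ vanishes near $y'$ exactly on the stable divisors. So its zero set near $\xi'$ is $E_{\xi'}$. Lemma \ref{criterion} finishes the proof.
\end{proof}

\section{Equivariant desingularization}\label{global}

Proposition \ref{key} can be used for finitely many stable points at a time. In complexity zero there are no others. In complexity one we treat the horizontal points first. This leaves finitely many bad fibres of $\varphi$, which must be corrected without spoiling the good ones.

\begin{algorithm}\label{alg} {\bf Equivariant log-resolution.}
\medskip

The input is a normal projective $G$-variety $X$ of complexity $c\leq1$, with an ample linearized line bundle, and a $G$-stable ideal $\mathfrak a\neq0$. After each blow-up we keep the names $X$, $X^\circ$ and $Y$ for the new model, chart and cover, and we replace $E$ by its inverse image.

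\begin{enumerate}
\item Construct $X^\circ$, $Y$ and, if $c=1$, the morphism $\varphi$, as in \ref{knop} and \ref{setup}. Blow up $\mathfrak a$.

\item Take the union of the sets $\mathcal F(y)$ over the horizontal stable points $y$, and resolve its elements by Lemma \ref{span}. Then apply Lemma \ref{span} to the ideal of the union of the horizontal stable prime divisors, and put $E=V(\mathfrak b)$. If $c=0$, go to step 5.

\item Choose a finite set $S\subset\mathbb P^1$ as in Lemma \ref{horizontal} below. Apply Lemma \ref{span} to the ideal of $\varphi^{-1}(S)$, and add the new divisor $V(\mathfrak b)$ to $E$.

\item Let $\mathcal F$ be the union of the sets $\mathcal F(y)$ over the stable points $y$ lying over $S$. For $f\in\mathcal F$, let $D_f$ be the part of $\dv(f)$ supported on $E$. Blow up
$$\prod_{f\in\mathcal F}\bigl(\OO_X+\OO_X(-D_f)\bigr).$$

\item Resolve the toroidal pair $(X,E)$ by Remark \ref{toroidal}(2).
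\end{enumerate}
\end{algorithm}

All the unions above are finite, by Lemma \ref{structure}(4). From step 2 on, $E$ is the support of a $G$-stable effective Cartier divisor. Its components are $G$-stable, so the sheaf in step 4 is $G$-stable.

\begin{lemma}\label{horizontal}
After step 2, let $Z\subset X$ be the union of $V(\mathfrak a\OO_X)$ and the exceptional locus of the blow-ups made so far.
\begin{enumerate}
\item If $c=0$, then $(X^\circ,E)$ is toroidal and $Z\cap X^\circ\subset E$.
\item If $c=1$, the same holds on $X^\circ\setminus\varphi^{-1}(S)$ for some finite set $S\subset\mathbb P^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The divisor $E$ contains every horizontal stable prime divisor of $X^\circ$. Indeed, such a divisor is either a strict transform or is exceptional for the last blow-up. Hence $E$ coincides with $E_\xi$ near each horizontal stable point $\xi$.

A stable point of the cover lying over $\xi$ maps to a horizontal stable point of the cover of step 1. So Proposition \ref{key} shows that $(X^\circ,E)$ is toroidal at $\xi$. Moreover $\xi\in E$ unless $\xi$ is the generic point of $X$, by Lemma \ref{structure}(1).

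Consider the non-toroidal locus of $(X^\circ,E)$, and the closure in $X^\circ$ of $Z\setminus E$. Both sets are closed and stable, and by the above they have no horizontal component. So they are empty if $c=0$. If $c=1$, they lie in finitely many fibres of $\varphi$.
\end{proof}

\begin{proposition}\label{output}
When the algorithm reaches step 5, the pair $(X,E)$ is toroidal. The divisor $E$ contains $V(\mathfrak a\OO_X)$ and the exceptional locus.
\end{proposition}

\begin{proof}
A non-empty closed $G$-stable subset contains a stable point of the chart, namely the generic point of any of its components. So for the first assertion it is enough to check the stable points of $X^\circ$. If $c=0$, this is Lemma \ref{horizontal}.

Let $c=1$. On the chart, step 3 is a local isomorphism away from $\varphi^{-1}(S)$. By Remark \ref{toroidal}(1), the pair is still toroidal away from $\varphi^{-1}(S)$ after step 4.

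Before step 4, the divisor $E$ contains all the stable prime divisors of the chart that are horizontal or lie over $S$. The components of $\dv(f)$ are stable. Hence $D_f=\dv(f)$ on a neighbourhood of $\varphi^{-1}(S)$ in $X^\circ$, and there
$$\OO_X+\OO_X(-D_f)=(1,f).$$
So step 4 resolves every $f\in\mathcal F$ at all points over $S$. By Proposition \ref{key}, the new chart is locally monomial at every stable point $\xi$ over $S$. The stable divisors through $\xi$ are horizontal or lie over $S$, and the new exceptional divisors lie in $E$. Therefore $E=E_\xi$ near $\xi$, and $(X,E)$ is toroidal there.

The set $Z$ of Lemma \ref{horizontal} pulls back into $E$ on the chart. Both sets are $G$-stable, so this holds everywhere. The exceptional loci of steps 3 and 4 lie in $E$ by construction.
\end{proof}

\begin{theorem}\label{main} {\bf Equivariant desingularization.}

Let $G$ be a connected reductive group over an algebraically closed field of arbitrary characteristic. Let $X$ be a $G$-variety of complexity at most one, and let $\mathfrak a\subset\OO_X$ be a non-zero $G$-stable ideal. Then there are a smooth $G$-variety $X'$, a $G$-stable simple normal crossing divisor $E'\subset X'$, and a projective birational morphism $\Pi:X'\to X$ such that:
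\begin{enumerate}
\item $\Pi$ is $G$-equivariant;
\item $\Pi$ restricts to an open immersion on $X'\setminus E'$;
\item $\mathfrak a\OO_{X'}$ is the ideal of a divisor supported on $E'$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Remark \ref{sumihiro} and normalization, there is a projective birational equivariant morphism $X_1\to X$, where $X_1$ is a $G$-stable open subset of a normal projective $G$-variety $X_2$ with an ample linearized line bundle.

Multiply $\mathfrak a\OO_{X_1}$ by the ideal of the set where $X_1\to X$ is not a local isomorphism. Extend the product to a $G$-stable ideal on $X_2$. A solution for $X_2$ and this ideal, restricted to the inverse image of $X_1$, is a solution for $X$ and $\mathfrak a$.

Now run Algorithm \ref{alg} on $X_2$. Steps 1 to 4 blow up $G$-stable sheaves. By Proposition \ref{output} they produce a toroidal pair whose boundary contains the exceptional locus and the zero set of the ideal, and the ideal is invertible. By Remark \ref{toroidal}(2), step 5 is equivariant and is an isomorphism outside the boundary. It gives a smooth variety with a simple normal crossing boundary.
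\end{proof}

\begin{corollary}
Let $G'\subset G$ be a closed subgroup scheme, not necessarily reduced, such that $G/G'$ has complexity at most one. Then $G/G'$ is the complement of a simple normal crossing divisor in a smooth projective $G$-variety.
\end{corollary}

\begin{proof}
Take a projective equivariant completion, and apply Theorem \ref{main} to the ideal of its boundary. The divisor $E'$ is $G$-stable, so it does not meet the open orbit.
\end{proof}

The next corollary replaces the characteristic zero statement that fails in Example \ref{example}.

\begin{corollary}
Every spherical homogeneous space $\Omega$ has a normal projective equivariant completion $X_0$ with the following property. If $X'$ is a normal $G$-variety with an equivariant birational morphism to $X_0$, then $(X',X'\setminus\Omega)$ is toroidal.
\end{corollary}

\begin{proof}
Start from a normal projective completion, and let $X_0$ be the model reached after step 2. All the non-generic stable points of its chart lie in $E$, so $E=X_0\setminus\Omega$. The inverse image of the chart meets every orbit of $X'$, and all the sets $\mathcal F(y)$ are resolved on it. By Proposition \ref{key}, the pair $(X',X'\setminus\Omega)$ is toroidal at each of its stable points. The non-toroidal locus is closed and $G$-stable, so it is empty.
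\end{proof}

\begin{remark}
Theorem \ref{main} does not say that $\Pi$ is an isomorphism over the whole smooth locus of $X$, or that it is a composite of blow-ups with smooth centres. The restriction on the complexity enters through Lemma \ref{structure}, where the invariant functions regular at a stable point form a valuation ring. This fails in complexity two, and we make no claim in that case.
\end{remark}

\end{document}
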